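\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Stein threefolds of finite type are algebraic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stein Manifold, Affine Variety, Open Embedding}

\begin{abstract}
We prove that any Stein threefold of finite type is biholomorphic to an open subset of a smooth rational affine threefold. The same holds in every dimension $n\ge3$ when the tangent bundle is trivial. In particular, these manifolds are open subsets of compact complex manifolds.
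\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected Stein manifold of dimension $n$. We say that $X$ is an \emph{algebraic domain} if it is biholomorphic to an open subset of a smooth affine variety. This requires some finiteness: the intersection form of an algebraic domain has finite rank, which excludes products of curves of infinite genus. We ask whether it is enough for $X$ to be of \emph{finite type}, i.e. to carry a strictly plurisubharmonic Morse exhaustion with finitely many critical points. For $n=1$, the answer is classically positive.

By a theorem of Stout \cite{Stout}, any relatively compact Stein open subset of $X$ is an algebraic domain (see also \cite{DLS,Lempert}). The affine variety is produced by approximating equations of $X$. It depends on the open subset, and its degree is not controlled along an exhaustion.

When one is allowed to deform the complex structure, embedding $X$ in a fixed manifold becomes a topological problem, by work of Eliashberg and of Forstneri\v c and Slapar \cite{CE,FS}.

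With the given complex structure, open embeddings have been constructed for special sources: normal bundles, by Forstneri\v c and Wold \cite{FW}, and suitable increasing unions, by Gorai and Paul \cite{GP}. A recent preprint \cite{Imm} proves that a parallelizable $X$ admits a local biholomorphism to $\CC^n$, but this map need not be injective. Our main result is the following.

\begin{THM}\label{T1}
Let $X$ be a Stein manifold of finite type and dimension $n\ge3$. Assume that $n=3$, or that $TX$ is trivial. Then $X$ is biholomorphic to an open subset of a smooth rational affine variety.
\end{THM}

This answers the question in dimension three. Rationality is specific to $n\ge3$: a curve of positive genus, or a surface whose intersection form has two positive directions, lies in no rational variety of the same dimension.

In fact, one explicit sequence of $n$-dimensional varieties $Y_d$, defined in Section \ref{S2}, serves for all $X$. Call \emph{formal embedding} a smooth open embedding $F:X\to Y_d$ which pulls back the complex structure to an almost complex structure homotopic to that of $X$. Under the assumptions of Theorem \ref{T1}, we will see that one exists for large $d$. It then remains to prove:

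\begin{THM}\label{T2}
If a Stein manifold $X$ of dimension $n\ge3$ has a formal embedding in $Y_d$, then there is an injective holomorphic map $X\to Y_d$.
\end{THM}

The variety $Y_d$ has a submersion $s$ onto $\CC$ with general fiber $\CC^{n-1}$. We follow the bumping method of \cite{F03}, and keep the slices of the image by these fibers holomorphically convex. A bump is easy to attach when it is cut out by $s$ and has convex slices: automorphisms of the fibers move it away from what is already embedded, much as in Kusakabe's work \cite{Kusakabe}. The main point is to reduce an arbitrary bump to this case. For this, we corrugate its base many times, by shears of the kind used in \cite{Globevnik}, until its cross-sections are so small that $s$ is almost linear on them. Blackwell's approachability strategy \cite{Blackwell} keeps the corrugations inside the domain of the given embedding.

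We do not settle the question for surfaces, nor for $n\ge4$ when $TX$ is not trivial. We also do not know whether the image can be made Runge.

\section{Formal embeddings}\label{S2}

\subsection{Some definitions}
Set $m=n-1\ge2$, with coordinates $(s,t)\in\CC\times\CC^m$. Let $Z_1\subset\CC^m$ be the $t_2$-axis. Let $q(t)$ be homogeneous of degree $d$, with an isolated critical point, and vanishing on $Z_1$. Set $Z_3=\{q=1\}$, and let $Z_2$ be a point outside $Z_1\cup Z_3$. If $\mathcal I$ is the ideal of $Z=Z_1\sqcup Z_2\sqcup Z_3$, we define
$$Y=Y_d=\mathrm{Spec}\ \CC[s,t][\mathcal I/s].$$
This is the deformation of $\CC^m$ to the normal bundle of $Z$. It is smooth, $s:Y\to\CC$ is a submersion, and $Y\cap\{s\ne0\}=\CC^*\times\CC^m$.

Denote by $Y^i\subset Y$ the open set where we keep, in the fiber $s=0$, only the component over $Z_i$. Then:
\begin{itemize}
\item $Y^1\simeq\CC^n$, with coordinates $s$, $x_2=t_2$ and $x_j=t_j/s$ for $j\ne2$;
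\item $Y^2\simeq\CC^n$, and the transition from $Y^1$ has Jacobian $s^{\pm1}$; hence $Y^1\cup Y^2$ has the homotopy type of a $2$-sphere on which $c_1(Y)=\pm1$;
\item $Y^3\simeq\{q(t)-sy=1\}$ is a Milnor fiber, so it is parallelizable and $(n-1)$-connected. In particular $Y$ is simply connected.
\end{itemize}

\subsection{Removing double points}

\begin{prop}\label{Pformal}
Under the assumptions of Theorem \ref{T1}, $X$ has a formal embedding in $Y_d$ for large $d$.
\end{prop}

\begin{proof}
The manifold $X$ can be isotoped into any neighborhood of a finite spine of dimension $\le n$. Let $e_1,\dots,e_g$ be its $n$-cells.

Fix a complex trivialization of $TY^3$. By the Smale--Hirsch theorem, each $\xi\in H_n(Y^3)$ is represented by an immersion of $S^n\times D^n$ whose differential is homotopic to that of the standard embedding in $\CC^n$. The self-intersection number $\mu(\xi)$ of its core, in $\ZZ$ or $\ZZ/2$, is a quadratic refinement of the intersection form \cite[Chapter 5]{Wall}.

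For large $d$, we can add lower degree terms to $q$ so that its zero set has $g$ singular points of type $t_1^3+t_2^7+t_3^2+\dots+t_m^2$. Thus $Y^3$ contains $g$ disjoint Milnor fibers of a stabilization of this singularity. Their intersection form is unimodular of rank $12$. It is skew for odd $n$, and is the sum of $\pm E_8$ and two hyperbolic planes for even $n$. In both cases we find mutually orthogonal pairs $(a_i,b_i)$, $1\le i\le g$, with $a_i\cdot b_i=1$ and $\mu(a_i)=\mu(b_i)=0$.

There is a map $X\to Y$ pulling $TY$ back to $TX$, whose image is a point or lies in a $2$-sphere. This is clear if $TX$ is trivial. If $n=3$, then $TX$ is determined by $c_1(X)$, and any degree two class on a $3$-complex is pulled back from $S^2$. By Smale--Hirsch, $X$ immerses in a small neighborhood of this image, with differential homotopic to a complex linear isomorphism. By general position, this neighborhood misses the spheres $a_i,b_i$, and the only double points of the spine are transverse crossings of open $n$-cells.

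Replace $e_i$ by its framed connected sum with the sphere $\xi_i=a_i+\sum_{j\ge i}n_{ij}b_j$. The condition on the differential is preserved. The intersection number of $e_i$ and $e_j$, $i<j$, changes by $\pm n_{ij}$, and the self-intersection number of $e_i$ by $\pm n_{ii}$. So we can make them all zero. Since $n\ge3$ and $Y$ is simply connected, the Whitney trick removes the double points by a regular homotopy. A neighborhood of the spine is now embedded.
\end{proof}

\section{Gluing vertical caps}

\subsection{Some notations}
We write \emph{$\OO$-convex} for compact and holomorphically convex, and keep \emph{convex} for its geometric meaning. We freely use the Oka--Weil theorem, upper semicontinuity of hulls, and the fact that open and closed parts of a hull can be treated separately. Two $\OO$-convex sets separated by the real part of a holomorphic function have $\OO$-convex union. We also use Rossi's local maximum principle \cite{Rosay}: if $W$ is open, a continuous plurisubharmonic function defined near $\widehat K\cap\overline W$ attains its maximum over this set on $K$ or on $\partial W$.

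\begin{lemma}\label{Lhull}
Let $K\subset X$ be $\OO$-convex, and let $g$ be an injective holomorphic map from a neighborhood $U$ of $K$ to a Stein manifold of dimension $n$. If the hull of $g(K)$ lies in $g(U)$, then $g(K)$ is $\OO$-convex.
\end{lemma}

\begin{proof}
For $\psi\in\OO(X)$, the function $\psi\circ g^{-1}$ is a uniform limit of global functions on the hull. So it is bounded there by $\max_K|\psi|$.
\end{proof}

In particular, maps close to the identity near $K$ preserve its $\OO$-convexity.

For a compact $K\subset Y$, let $K^s$ be the union of the hulls of the slices $K\cap\{s=c\}$. It is the hull of $K$ for the algebra $\OO(Y)[\bar s]$, so it depends upper semicontinuously on $K$. A map $f$ to $Y$ is \emph{admissible} on an $\OO$-convex set $K\subset X$ if it is holomorphic and injective near $K$, and $f(K)^s=f(K)$. By Lemma \ref{Lhull} applied to slices, $f$ is then admissible on every $\OO$-convex subset of some neighborhood of $K$.

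An \emph{end} of a compact $K\subset X$ is a chart $(u,x):V\to\CC\times\CC^m$ such that the \emph{cap} $K\cap\{\re u\ge-\delta\}$ is compact for small $\delta>0$. Conditions on $u$ always refer to points of $V$. The \emph{front} is $K\cap\{\re u=0\}$, the \emph{leaves} are the level sets of $u$ in the cap, and
$$K_u=K\setminus\{\re u>0\}.$$
If $K$ is $\OO$-convex, so is $K_u$, by the local maximum principle. The following is a special case of Forstneri\v c's splitting theorem \cite[Theorem 4.1]{F03}.

\begin{lemma}\label{Lsplit}
Let $(u,x)$ be an end of an $\OO$-convex set $K$, and $\delta>0$ small. Let $\gamma$ be holomorphic and close to the identity on a fixed neighborhood of the collar $K\cap\{-2\delta\le\re u\le-\delta\}$. Then $\gamma\circ a=b$ near the collar, where $a$ and $b$ are injective, holomorphic and close to the identity on fixed neighborhoods of $K\setminus\{\re u>-\delta\}$ and $K\cap\{\re u\ge-2\delta\}$ respectively. If $\gamma$ preserves a holomorphic submersion defined near $K$, so do $a$ and $b$.
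\end{lemma}

Thus two embeddings $f,g$ which are close near the collar glue into one map, given by $f\circ a$ and $g\circ b$.

\subsection{Extension along the base}

\begin{prop}\label{Pvertical}
Let $K$ be $\OO$-convex, and $S$ a holomorphic function without critical points near $K$. Let $(u,x)$ be an end of $K$ such that $u$ is an affine function of $S$ and the leaves are convex in $x$. Let $f$ be admissible on $K_u$, with $s\circ f=S$. Then there is $f'$ admissible on $K$, with $s\circ f'=S$, as close as we wish to $f$ near any given compact subset of $K_u$ missing the front.
\end{prop}

\begin{proof}
Use $c=u$ as affine coordinate on the base of $s$, and let $c_0$ correspond to $s=0$. Moving the front slightly outwards, we may assume $\re c_0\ne0$. Let $T$ be the image of the front, $I\subset i\RR$ its projection, and $T'$ the rest of $f(K_u)$ over $I$. These are disjoint compact subsets of $Y^1=\CC^n$. Fix $R$ larger than $|x|+1$ on the cap.

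\textbf{Step 1.} We construct an isotopy of injective holomorphic maps near $T\cup T'$, preserving $c$ and keeping the image polynomially convex. It starts at the identity. Its final map is $(u,x)\circ f^{-1}$ near $T$, and sends $T'$ into $\{\re x_2>R\}$. As $\bar c=-c$ on $I$, polynomial convexity can be checked on slices.

By a partition of unity, choose a polynomial $\sigma(c)$ such that, for $c\in I$, the convex hull of $\sigma(c)$ and the leaf stays close to the front. Fixing $T'$, contract the leaves by $x\mapsto\sigma+\lambda(x-\sigma)$. The slices remain polynomially convex because $f$ is admissible. For very small $\lambda$, deform the embedding of the leaves to its affine part $p(c)+\lambda M(c)(x-\sigma)$.

The complement of a polynomially convex set in $\CC^m$, $m\ge2$, is connected and simply connected \cite{F94}. So each $p(c)$ is joined, outside the slice of $T'$, to a fixed far point $p_\infty$ with $\re x_2\ll0$. Such a path serves for nearby $c$, and any two are homotopic. Subdividing $I$, we get a homotopy from $p$ to $p_\infty$ avoiding $T'$. Deform also $M$ to the identity, and approximate these homotopies by ones polynomial in $c$. If $\lambda$ is small enough, the slices remain polynomially convex. Finally expand the leaves to $x\mapsto p_\infty+x$, and translate everything by $-p_\infty$.

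\textbf{Step 2.} The isotopy has the same properties on a small polynomially convex neighborhood $\TT$ of $T\cup T'$. Let $B$ be the projection of the cap. Choose $\delta$ so that $f(K\cap\{S=c\})$ lies in the interior of $\TT$ when $c\in B$ and $|\re c|\le2\delta$; here $S$ is read in the coordinate $c$. Let $\Delta$ be a small closed disc centered at $c_0$. For a large constant $A$, the function
$$k(c)=e^{Ac}(1-c/c_0)$$
satisfies $|k|<1$ on the collar, and $|k|\ge2$ on $(B\setminus\Delta)\cap\{\re c\ge2\delta\}$.

By the Anders\'en--Lempert theorem with parameters \cite{Kutz}, the final map of such an isotopy is a uniform limit of automorphisms of $\CC^n$ preserving $c$. We get an automorphism $\Theta$ close to the final map on $\TT$, and close to the translation $x_2\mapsto x_2+R'$ on the product of $\Delta$ and a very large ball. We take $R'$ much larger than $R$ and than the maximum of $|t_2|$ on $f(K_u)$. Set
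$$g(c,x)=\Theta^{-1}\bigl(c,\ x_1+k(c)^N,\ x_2,\dots,x_m\bigr).$$
For large $N$, $g$ is close to $f$ near the collar. Lemma \ref{Lsplit} glues them into $f'$, with $s\circ f'=S$.

\textbf{Step 3.} We check injectivity and $\OO$-convexity slice by slice. Only $c\in B$ with $\re c>-\delta$ matter. Then the slice is the union of two embedded $\OO$-convex pieces: the image of the leaf, and the rest. It suffices to separate them by the real part of a holomorphic function on the fiber.

If $\re c\le2\delta$, or if $c\in\Delta$ and $|k|\ge1/2$, use $x_2\circ\Theta$. If $c\in\Delta$ and $|k|\le1/2$, use $t_2$. In the remaining case $|k|\ge2$, and the rest stays in a compact subset of $Y^1$ independent of $N$. Then a multiple of $x_1\circ\Theta$ works for large $N$.
\end{proof}

\section{Gluing convex caps}

Let $E\subset X$ be $\OO$-convex, with an end $z=(z_1,z')$ defined on a convex coordinate domain $V$ and having nonempty front. Assume that $E=E^0$ has a basis of $\OO$-convex neighborhoods $E^\delta$ with $E^\delta\cap V=\{\rho\le\delta\}$, where $\rho$ is smooth and strongly convex on $V$. We now prove:

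\begin{prop}\label{Pconvex}
Any map $f$ admissible on $E_{z_1}$ is a uniform limit, near $E_{z_1}$, of maps admissible on $E$.
\end{prop}

\subsection{Some notations}
Put $A=E_{z_1}$. For small $r>0$, $f$ is admissible on $L=E^{4r}\setminus\{\re z_1>r\}$. Put $\varrho=\rho-4r$ and $S=s\circ f$.

Precompose $f$ with a generic small composition of flows of global vector fields. By Sard's theorem, we may then assume that $d_{z'}S=0$ transversally defines a smooth curve near the cap. On a compact part of this curve, $z_1$ has finitely many critical values. We replace $z_1$ by $z_1-r'$, for a generic $r'\in(0,r)$. Then $E_{z_1}$ lies in the interior of $L$, and $A$ misses the front. We may assume the front is still nonempty. Set
$$G_\theta=\{y:\varrho(\theta,y)\le0\},\qquad I=\{\theta\in i\RR: G_\theta\ne\emptyset\}.$$
The convex sets $G_\theta$ vary continuously along the segment $I$. Near them, the critical points of $S(\theta,\cdot)$ are nondegenerate. They form a set $\mathrm{Cr}_\theta$ of uniformly separated points, and
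\begin{equation}\label{morse}
|d_yS(\theta,y)|\ge\mathrm{const}\cdot\min\{1,\dist(y,\mathrm{Cr}_\theta)\}.
\end{equation}

An end $(u,x)$ of $E$ is \emph{round} if its leaves are convex and $E$ has, near the cap, a defining function strongly convex in $x$. Roundness persists if we compose the chart with a map close to the identity, or replace the level sets of $u$ by uniformly close holomorphic graphs. Indeed, a new leaf lies over a small convex neighborhood of an old one, and the defining function stays strongly convex on the graph.

A \emph{position} consists of a round end $(u,x)$ of $E$, an end $(v,y)$ of $L$ with $y=z'$, and an injective holomorphic map $\alpha$ near $E_u$, such that:
\begin{itemize}
\item $\alpha(E_u)$ is $\OO$-convex and lies in the interior of $L$;
\item for small $\delta$, the conditions $\re u\ge-\delta$ and $\re v\circ\alpha\ge-\delta$ define the same subset of $E_u$, and $v\circ\alpha=u$ near it.
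\end{itemize}
We start from $u=v=z_1$ and $\alpha=\mathrm{id}$. For $\tau\in i\RR$, let $Q_\tau\subset\CC^m$ be the convex hull of the image of the leaf $u=\tau$ under $y\circ\alpha$. It may be empty.

\subsection{Corrugation lemmas}
A first lemma produces new ends.

\begin{lemma}\label{Lend}
Let $(w,x)$ be an end of a compact set, and $0<a\le1$. Let $h_N$ be holomorphic on a fixed neighborhood of the cap, with $|h_N|\le\log N$ there, and $|h_N|\le1-2\delta$ on a fixed neighborhood of the front. Put
$$\zeta=ae^{Nw}+h_N,\qquad w'=Nw+\log a-\log(1-h_N/\zeta).$$
For large $N$, $(w',x)$ is an end, defined on $\{|\zeta|>1-\delta\}$ near the cap, and $e^{w'}=\zeta$. The level sets of $w'$ are graphs $w=w'/N+O(1/N)$.
\end{lemma}

\begin{proof}
On this set, $|h_N/\zeta|\le1-\delta$ and $\re w\ge-C/N$. So the new cap is compact. Given $(w',x)$, we recover $w$ from
$$Nw=w'-\log a+\log\bigl(1-e^{-w'}h_N(w,x)\bigr).$$
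By Cauchy's estimates, this is a fixed point equation for a contraction near $w'/N$.
\end{proof}

The next lemma shears $\alpha$ along the front without creating a hull.

\begin{lemma}\label{Ltwist}
Fix a position, and a compact $\KK\subset i\RR\times\CC\times\CC^m$ containing all $\{(\tau,0)\}\times Q_\tau$. Let $T(v,\kappa,y)=(v,\kappa,\Sigma(v,\kappa,y))$ be a biholomorphism from an open $\UU\supset\KK$ onto $\UU'$, equal to the identity for $\kappa=0$. Assume that:
\begin{itemize}
\item $\UU'$ contains the convex hull of each slice $T(\KK)\cap\{v=\tau\}$;
\item $(v,y)$ is an interior point of $L$ whenever $(v,\kappa,y)\in\UU\cup\UU'$.
\end{itemize}
Let holomorphic maps $y_N$ tend to $y\circ\alpha$ near the front. Then there are $b_N\to\mathrm{id}$ near the cap, and injective holomorphic maps $\alpha_N$ tending to $\alpha$ near compact subsets of $E_u$ missing the front. Near the front, they are given by
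$$\alpha_N=\bigl(u,\Sigma(u,e^{Nu},y_N)\bigr)\circ b_N$$
wherever this is defined.

Moreover, let $A_N\subset E$ be $\OO$-convex sets accumulating only on $E_u$. Suppose that $(u,e^{Nu},y_N)\circ b_N$ is bounded and accumulates only on $\KK$ along every sequence $p_N\in A_N$ tending to the front. Then, for large $N$, $\alpha_N$ is defined near $A_N$, and $\alpha_N(A_N)$ is an $\OO$-convex subset of the interior of $L$.
\end{lemma}

\begin{proof}
On a thin collar $-2\delta\le\re u\le-\delta$, the map $(u,\Sigma(u,e^{Nu},y_N))$ tends to $\alpha$. Lemma \ref{Lsplit} gives $b_N$ and $\alpha_N$. The domain of $\alpha_N$ is a fixed small neighborhood of $E_u$, minus the points near the front where the triple leaves $\UU$. It contains $A_N$ for large $N$. Near the front, $\alpha_N$ is injective because $T$ is, and $v\circ\alpha_N=u\circ b_N$. Elsewhere it is close to $\alpha$. Hence it is injective.

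Let $H_N\subset L$ be the hull of $\alpha_N(A_N)$. By the local maximum principle, $e^{Nv}$ is bounded on $H_N$ independently of $N$. Let $p_N\in H_N$ tend to the front of $L$, with $(v,e^{Nv},y)\to(\tau,\kappa_0,y_0)$. For a real linear form $\ell$, apply the local maximum principle on $H_N\cap\{\re v\ge-\delta\}$ to
$$\ell(e^{Nv},y)+M\re\bigl(v+(v-\tau)^2\bigr).$$
Let $N\to\infty$, then $M\to\infty$. We find that $\ell(\kappa_0,y_0)$ is at most the supremum of $\ell$ on $T(\KK)\cap\{v=\tau\}$. So $(\tau,\kappa_0,y_0)$ is in the convex hull of this slice.

Consequently there is $\delta_1>0$ such that, for large $N$, the triple $(v,e^{Nv},y)$ stays in a fixed compact subset of $\UU'$ on $H_N\cap\{\re v\ge-2\delta_1\}$. Applying $T^{-1}$ and forgetting $\kappa$ defines a holomorphic map $\Pi_N$ from a neighborhood of this set to $L$. It tends to the identity where $\re v\le-\delta_1/2$, and $\Pi_N\circ\alpha_N\to\alpha$.

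Let $\varphi\ge0$ be a continuous plurisubharmonic function on $X$ vanishing exactly on $\alpha(E_u)$, and let $\eta>0$. Take $\varphi$ away from the front and $\varphi\circ\Pi_N+\eta(\re v+\delta_1)$ near it, with their maximum on $|\re v+\delta_1|\le\delta_1/2$. For large $N$ this is plurisubharmonic near $H_N$. It is at most $\eta\delta_1+o(1)$ on $\alpha_N(A_N)$, hence on $H_N$. As $\eta$ is arbitrary, each $p\in H_N$ is close to $\alpha(E_u)$, except where $\re v\ge-\delta_1$, and there $\Pi_N(p)$ is close to $\alpha(E_u)$. In both cases $p$ is in the image of $\alpha_N$. We conclude by Lemma \ref{Lhull}.
\end{proof}

The key step is to make the sets $Q_\tau$ small. Put $C_0=1+\max_{E\cap V}|z'|$.

\begin{lemma}\label{Lthin}
Given $\Lambda>1$, for every small $\mu>0$ there are a position, a segment $J\subset i\RR$ containing all $\tau$ with $Q_\tau\ne\emptyset$, and continuous maps $\theta:J\to I$ and $c:J\to\CC^m$, such that:
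\begin{enumerate}
\item $\alpha$ is as close as we wish to the identity near $A$, and $A\subset E_u$ misses the front;
\item $\{v=\tau\}$ contains a graph over $G_{\theta(\tau)}$, as $C^1$-close as we wish to $z_1=\theta(\tau)$;
\item $|y-c(\tau)|\le C_0\mu$ and $\varrho(\theta(\tau),y)\le-r\mu$ for $y\in Q_\tau$;
\item $\dist(c(\tau),\mathrm{Cr}_{\theta(\tau)})\ge\Lambda\mu$.
\end{enumerate}
\end{lemma}

We postpone its proof, and show how it gives the proposition.

\begin{proof}[Proof of Proposition \ref{Pconvex}]
We take $\Lambda$ large, then $\mu$ small. Consider $\tau$ with $Q_\tau\ne\emptyset$, and omit $\theta=\theta(\tau)$ from $\varrho$. Write $d_yS(\theta,c)=\gamma\ell$, with $\gamma>0$ and $|\ell|=1$. From now on, $S(v,y)$ denotes $S$ in the chart $(v,y)$. By \eqref{morse}, (2) and (4), for any fixed $C$ we have
\begin{equation}\label{linear}
\gamma^{-1}d_yS(\tau,y)=\ell+O(1/\Lambda)\quad\text{on } G_\theta\cap\{|y-c|\le C\mu\}.
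\end{equation}

\textbf{Step 1.} There is a vector $e=e(\tau)$, bounded independently of $\Lambda$ and $\mu$, with
\begin{equation}\label{room}
\ell(e)=1,\qquad\varrho\bigl(y+\ell(y'-y)e\bigr)<-r\mu/2\quad\text{for }y,y'\in Q_\tau.
\end{equation}
Indeed, write $\partial\varrho(c)=\beta\ell+\nu$ with $\nu\perp\ell$, and fix $\epsilon_0\ll r/C_0$. If $|\nu|\le\epsilon_0$, take the unit vector with $\ell(e)=1$. By Taylor's formula, the left side of the inequality is $\varrho(y')+O(\epsilon_0C_0\mu+\mu^2)$. If $|\nu|>\epsilon_0$, take a bounded $e$ with $\ell(e)=1$ in the kernel of $\partial\varrho(c)$. The left side is then $\varrho(y)+O(\mu^2)$. The inequality is convex in $e$ and open in $(\tau,e)$. So $e(\tau)$ can be chosen continuous. We replace it by a close polynomial $e(v)$.

\textbf{Step 2.} Define $T$ implicitly by
$$\kappa=S(v,y+ke)-S(v,y),\qquad\Sigma=y+ke.$$
Here $v$ is near $\tau$, and $(k,y)$ ranges over the convex set where both $y$ and $y+ke$ lie in $\{\varrho<-r\mu/4,\ |\cdot-c|<C\mu\}$, with $C$ large and fixed. By \eqref{linear}, $\kappa/\gamma$ is $C^1$-close to $k$. So $T$ is a biholomorphism, the identity for $\kappa=0$.

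By \eqref{room}, the convex set $\{y\in Q_\tau,\ \ell(y)+k\in\ell(Q_\tau)\}$ lies at distance at least $\mathrm{const}\cdot\mu$ from the boundary of this range. The nonlinearity is $O(\mu/\Lambda)$. Hence the hypotheses of Lemma \ref{Ltwist} hold for
$$\KK_0=\{(\tau,\kappa,y):\ y\in Q_\tau,\ S(\tau,y)+\kappa\in\mathrm{conv}\,S(\tau,Q_\tau)\}.$$
Fix a small $\delta>0$ and a large integer $g$, and put $\vartheta_j=2\pi j/g$. Let $R(\tau,j,\delta)$ be $3\delta$ plus the maximum of $\re(e^{-i\vartheta_j}S\circ\alpha)$ over the points of the front with $|u-\tau|\le\delta$, or $0$ if there are none. Let $\KK$ be the set where
$$y\in Q_\tau,\qquad\re\bigl(e^{-i\vartheta_j}(S(\tau,y)+\kappa)\bigr)\le R(\tau,j,2\delta)\ \text{ for all }j,$$
together with $\KK_0$. It lies in an arbitrarily small neighborhood of $\KK_0$, so it also satisfies the hypotheses.

The front is polynomially convex in the chart $(u,x)$. Approximate $S\circ\alpha$ near it by polynomials $H_N$, so slowly that $|H_N|\le\log N$ near the cap. Moving $y\circ\alpha$ along $e$, we get $y_N\to y\circ\alpha$ with $S(u,y_N)=H_N$. Apply Lemma \ref{Ltwist}, and replace the chart $(u,x)$ by its composition with $b_N$. Then
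$$S\circ\alpha_N=\kappa+H_N,\qquad\kappa=e^{Nu}.$$
This function extends to a holomorphic function $S_N$ near the whole of $E$.

\textbf{Step 3.} For $j\in\ZZ$, put $R_j=R(i\vartheta_j/N,j,\delta)$ and
$$u_j=e^{-i\vartheta_j}S_N-R_j\quad\text{on}\quad V_j=\{|N\im u-\vartheta_j|<3\pi/4,\ |\kappa|>\delta/2\}.$$
For large $N$, a point of $\overline{V_j}$ near $E$ is of one of two kinds. Either it is close to the front, and $\re(e^{-i\vartheta_j}H_N)\le R_j-2\delta$. Or $|\kappa|$ is exponentially larger than $|H_N|+|R_j|$. So $\re u_j\ge-\delta$ forces $\re(e^{-i\vartheta_j}\kappa)\ge\delta$ in the first case, and $|N\im u-\vartheta_j|\le\pi/2+o(1)$ in the second. Hence this condition cuts out a compact subset of $E\cap V_j$.

There, the equation $Nu=\log(S_N-H_N(u,x))$ is solved for $u$ by contraction, as in Lemma \ref{Lend}. Therefore $(u_j,x)$ is a round end of $E$, and only finitely many of these caps are nonempty.

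Let $A_N$ be $E$ minus all the sets $\{\re u_j>0\}$. It is $\OO$-convex, and contains no point of the second kind. At its points near the front, $\re(e^{-i\vartheta_j}S_N)\le R_j$ whenever $|N\im u-\vartheta_j|\le\pi$. This holds by definition in $V_j$, and because $\re(e^{-i\vartheta_j}\kappa)\le\delta/2$ outside $V_j$. So Lemma \ref{Ltwist} applies to $A_N$, and $f\circ\alpha_N$ is admissible on $A_N$. The function $S_N$ has no critical point on $E$.

Now put the caps back one at a time. Each $u_i$ is constant on leaves, so a leaf of $u_j$ in an intermediate set is empty or is a whole leaf of $E$. Proposition \ref{Pvertical} applies at each stage, and gives the desired map.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lthin}]
Fix $\eta\ll r\mu$, and let $G_\theta^\eta$ be the closed $\eta$-neighborhood of $G_\theta$. We perform finitely many moves, their number being fixed in advance. The sign $\approx$ denotes an error which can be made arbitrarily small by taking $N$ large in each move.

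We maintain a position satisfying (1), a segment $J$, and continuous families $\theta(\tau)\in I$ and $P_\tau$ of affine maps of $\CC^m$, for $\tau\in J$, such that:
\begin{itemize}
\item on the front of $L$, $v$ lies in the interior of $J$ and $z_1\approx\theta(v)$;
\item $\{v=\tau\}$ contains a graph $z_1\approx\theta(\tau)$ over $G^\eta_{\theta(\tau)}$;
\item on the front of $E$, $z_1\approx\theta(u)$ and $y\circ\alpha\approx P_u(z')$.
\end{itemize}
Initially $J$ is slightly larger than $I$, $\theta$ is the projection on $I$, and $P_\tau=\mathrm{id}$.

\textbf{Step 1: one move.} Let $0<\epsilon<1$. Take continuous families of affine functions $\lambda_\tau$ and vectors $e_\tau$ with
$$|\lambda_\tau|<1\ \text{ on }G^\eta_{\theta(\tau)},\qquad d\lambda_\tau(e_\tau)=\epsilon.$$
Assume that $\varrho(\theta(\tau),y+\kappa e_\tau)\le-r\mu$ for $y\in Q_\tau$ and $|\kappa|\le2$. After approximation, $\lambda$ is polynomial in $\tau$, and $e$ is holomorphic near $J$.

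As in the previous proof, choose $y_N\to y\circ\alpha$ so that $h_N=\lambda_u(y_N)$ is a polynomial in $(u,x)$, bounded by $\log N$ near the cap. Apply Lemma \ref{Ltwist} with $\Sigma=y+\kappa e_v$ and $\KK=\{|\kappa|\le2,\ y\in Q_\tau\}$. Apply Lemma \ref{Lend} to
$$e^{Nu}+h_N\ \text{ near the cap of }E,\qquad(1-\epsilon)e^{Nv}+\lambda_v(y)\ \text{ near the cap of }L.$$
Compose the first end with $b_N$. We obtain ends $u'$ and $v'$, the first one round. The second is also defined near the graphs over $G_\theta^\eta$.

The two displayed functions correspond under the shear $y\mapsto y+e^{Nv}e_v$, so $v'\circ\alpha_N=u'$. On $E_{u'}$ we have $|\kappa|\le2$, so $\alpha_N(E_{u'})$ is $\OO$-convex. This is a new position. On its front, $\kappa=e^{u'}-h_N$. Hence the three properties hold again, with
$$J'=NJ,\qquad\theta'(\tau')=\theta(\tau),\qquad P'_{\tau'}=P_\tau+(e^{\tau'}-\lambda_\tau\circ P_\tau)\,e_\tau,\qquad\tau=\tau'/N.$$

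\textbf{Step 2: the strategy.} We group the moves in rounds of $m$. We claim that after $k$ rounds we can have $P_\tau(y)=c(\tau)+\mu_ky$, where $\mu_k=(1-\epsilon)^k$ and
$$d(\tau):=\dist\bigl(c(\tau),(1-\mu_k)G_{\theta(\tau)}\bigr)\le3\eta.$$
Assume this for some $k$. Let $\pi$ be the point of $(1-\mu_k)G_\theta$ nearest to $c$. Along the segment $J$, choose a continuous unitary frame $\nu_1,\dots,\nu_m$ with $\nu_1=(c-\pi)/d$ wherever $d\ge\eta$. Let $h$ be the maximum of $\re\langle\cdot,\nu_1\rangle$ on $G_\theta$, attained at $p$. For $R$ large, depending only on $\eta$ and $L$, the functions
$$\lambda^1=\frac{\langle y,\nu_1\rangle-h-2\eta+R}{R},\qquad\lambda^j=\frac{\langle y,\nu_j\rangle}{R}\quad(j\ge2)$$
have modulus less than $1$ on $G_\theta^\eta$. Perform the $m$ moves with these functions and the vectors $\epsilon R\nu_j$, rescaling the parameter each time. They replace $P$ by $(1-\epsilon)P+\epsilon\xi$, where $|\xi|\le CR$ and $\re\langle\xi-p,\nu_1\rangle\le2\eta$.

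By convexity, $(1-\epsilon)\pi+\epsilon p\in(1-\mu_{k+1})G_\theta$. So the new distance is at most $|(1-\epsilon)(c-\pi)+\epsilon(\xi-p)|$. If $d\le\eta$, this is at most $\eta+O(\epsilon R)$. If $\eta\le d\le3\eta$, its square is at most
$$\bigl((1-\epsilon)d+2\epsilon\eta\bigr)^2+O(\epsilon^2R^2)\le(3-\epsilon)^2\eta^2+O(\epsilon^2R^2).$$
For small $\epsilon$, the claim follows in both cases.

Choose $\epsilon$ so that $\mu_k=\mu$ for some $k$, and stop there. On the front of $E$ we have $\varrho\le-4r$. So convexity gives, after each round,
$$\varrho(\theta,c+\mu_kz')\le\mu_k\varrho(\theta,z')+O(\eta)\le-3r\mu.$$
The displacements within a round are $O(\epsilon R)\ll r\mu$. Thus all the moves are allowed. We have obtained (1), (2) and (3), the latter with $2r\mu$ in place of $r\mu$.

\textbf{Step 3: avoiding critical points.} Since $m\ge2$, there is a continuous $e_\tau$ of length $1000\Lambda\mu$ lying in the kernel of $\partial_y\varrho(\theta,c)$ wherever this form has norm at least $\sqrt\mu$. Then $\varrho(\theta,y+\kappa e_\tau)=\varrho(\theta,y)+o(\mu)$ for $y\in Q_\tau$ and $|\kappa|\le2$. Approximate $e$ by a polynomial, and apply Lemma \ref{Ltwist} with $\Sigma=y+\kappa e_v$ and $y_N=y\circ\alpha$.

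In the strip $|\re w|\le1/2$, put $\tau=i\im w/N$, and call $w$ bad if $\tau\in J$ and $c(\tau)+e^we_\tau$ is within $\Lambda\mu$ of $\mathrm{Cr}_{\theta(\tau)}$. For large $N$, the data are almost constant on any window of height $10$, and at most one critical point is involved. On such a window, the bad values of $e^w$ lie in a disc of radius $1/100$. So some real analytic graph $\Gamma$ over the imaginary axis, inside the strip, avoids all bad points.

Let $\omega$ map the right side of $\Gamma$ conformally onto the right half-plane, fixing infinity. It extends across $\Gamma$. Set $u'=\omega(Nu)\circ b_N$ and $v'=\omega(Nv)$. On $E_{u'}$ we have $|\kappa|\le2$, so this is a position. It satisfies (1)--(4), with new center $c(\tau)+e^we_\tau$ at the parameter $\omega(w)$, $w\in\Gamma$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

We first cross the regular levels of an exhaustion.

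\begin{lemma}\label{Lregular}
Let $A\subset A'$ be compact sublevel sets of a smooth strictly plurisubharmonic function on a Stein Runge domain of $X$, with no critical value at or between their levels. Any map admissible on $A$ is a uniform limit, near $A$, of maps admissible on $A'$.
\end{lemma}

\begin{proof}
By the usual decomposition into convex bumps \cite[Section 5.10]{Fbook}, we may assume $A=\{\rho_0\le0\}$ and $A'=\{\rho_1\le0\}$. Here $\rho_0=\rho_1$ outside a compact subset of a coordinate ball $V$ meeting $A$, and both are strongly convex near $\overline V$. Let $U$ be a neighborhood of $A$ such that the map is admissible on its $\OO$-convex subsets.

Choose affine functions $u_1,\dots,u_k$ with $\re u_i<0$ on $A\cap\overline V$, and $\max_i\re u_i>0$ on $A'\setminus U$. For small $\eta$, choose strongly convex $\psi_i\le\re u_i-3\eta$ close to $\re u_i$. Let $M$ be the regularized maximum with parameter $\eta$. Define $E_i$ by $M(\rho_1,\psi_1,\dots,\psi_i)\le\eta$ in $V$, and by $\rho_1\le\eta$ outside.

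These sets, and the slightly larger sublevel sets, are $\OO$-convex by the local maximum principle. Moreover $A'\subset E_0$, $E_k\subset U$, and $A\subset(E_{i-1})_{u_i}\subset E_i$. Apply Proposition \ref{Pconvex} for $i=k,\dots,1$.
\end{proof}

For critical levels we need a fibered version of the generic convexity of totally real submanifolds \cite{LW}. It comes from a dimension count: the $n+1$ functions $s,\bar s,t_1,\dots,t_m$ satisfy a relation on a disc of dimension at most $n$.

\begin{lemma}\label{Ldisc}
Let $K=K^s\subset Y$, and let $F:D\to Y$ be a totally real embedding of a closed disc, with $F(\partial D)$ in the interior of $K$. Put $D_0=F^{-1}(Y\setminus\mathrm{int}\,K)$. For any neighborhood $\Omega$ of $K\cup F(D)$, a $C^2$-small perturbation of $F$, supported near $D_0$, achieves $(K\cup F(D))^s\subset\Omega$.
\end{lemma}

\begin{proof}
Let $B\subset D_0$ be the set where $\ker d(s\circ F)$ has real dimension at least $m$. After a generic perturbation, $B$ is empty if $\dim D<n$. If $\dim D=n$, it is the critical curve of a generic map to the plane, and it meets each fiber in a finite set. So $K\cup F(B)$ has $\OO$-convex slices. Thus $(K\cup F(D_1))^s\subset\Omega$ for some compact neighborhood $D_1$ of $B$.

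Near a point outside $B$, choose global functions $t=(t',t_m)$ giving coordinates on the fibers, such that $(s,\bar s,t')\circ F$ is a totally real embedding. On a small totally real disc, polynomials are $C^2$-dense \cite{RS}. Cover the rest of $D_0$ by such small discs $D_2,\dots,D_l$; they satisfy $F(D_j)^s=F(D_j)$. We add them one at a time.

Let $K'$ be a compact neighborhood of $K$ and of the pieces already treated, with $(K')^s\subset\Omega$. Fix a large $\OO$-convex set $W\subset Y$ containing everything in its interior. Choose finitely many $P_i\in\OO(Y)[\bar s]$ with $|P_i|<1$ on $F(D_j)$ and $W\cap\{\max_i|P_i|\le2\}\subset\Omega$.

Approximate $t_m\circ F$ near $D_j$ by a polynomial $g(s,\bar s,t')$. For large $N$, a $C^2$-small change of $t_m\circ F$ puts $F(D_j)$ inside
$$H=\{t_m=g+P_i^N\}.$$
The slices of $H$ are analytic sets, so $(K'\cup F(D_j))^s\subset(K')^s\cup(H\cap W)$. For large $N$, we have $|P_i|<2$ on $H\cap W$. Hence
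$$(K'\cup F(D_j))^s\subset\Omega\cup\{|P_i|<2\}.$$
This inclusion survives all sufficiently small further perturbations. Doing this for each $i$ in turn gives $(K'\cup F(D_j))^s\subset\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Call \emph{partial solution} on $A$ a formal embedding $F$ which is admissible on $A$, with homotopy of almost complex structures $J_t$ constant near $A$. Take a strictly plurisubharmonic Morse exhaustion, with distinct critical values and in normal form at its critical points \cite[Section 3.10]{Fbook}. The normal form charts can be made of global functions. Starting from $A=\emptyset$, we construct partial solutions on larger and larger sublevel sets.

\textbf{Regular step.} Lemma \ref{Lregular} gives $f$ admissible on $A'$ and close to $F$ near $A$. Near $A$, the two maps are isotopic through holomorphic embeddings. Since $A'$ is $A$ with a collar attached, this extends to a smooth isotopy of $A'$, and then to an ambient isotopy of $Y$. So $f$ extends to a formal embedding. As $A'$ retracts onto $A$, the homotopy $J_t$ can be made constant near $A'$.

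\textbf{Critical step.} Let $A\Subset A_1\Subset A_2$ be sublevel sets just below a critical value, and $F$ a partial solution on $A_2$. Let $D$ be the stable disc, a real linear disc in the normal form chart, with boundary in $A$.

By Gromov's h-principle for totally real embeddings \cite[Corollary 7.30]{CE}, there is an isotopy of $D$, fixed near $A_2$, through discs totally real for $J_t$. Extend it to an isotopy of $X$ whose differentials along $D$ are complex linear from $J_0$ to $J_t$. Precomposing $F$, we may assume that $dF$ is complex linear along $D$, and that $J_t$ is constant there.

Perturb $F|_D$ by Lemma \ref{Ldisc}, with $K=F(A_2)$ and a thin neighborhood $\Omega$. As $F$ is admissible on a slightly larger sublevel set, we can do so away from $A_2$. Mergelyan's theorem for handlebodies \cite[Section 3.8]{Fbook}, \cite{FFW} approximates the result by $f$, holomorphic near $A_2\cup D$, uniformly near $A_2$ and in $C^2$ on $D$. We also approximate the normal derivatives along $D$, by adding terms $z_jh_j$, where $z_j$ are the coordinates vanishing on $D$. (For this we embed $Y$ in an affine space and use a holomorphic retraction.) Then $f$ is injective near $A_2\cup D$, and $H=f(A\cup D)^s\subset\Omega$.

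Let $0\le\chi\le1$ be smooth on $Y$, zero near $F(A_1)$, and equal to $1$ outside a compact subset of the interior of $F(A_2)$. For a small $\eta>0$, fixed before $\Omega$ and $f$, the function
$$\dist(\cdot,f(D))^2+\eta(\chi-1)$$
is plurisubharmonic on a uniform neighborhood of $F(D)\cap\mathrm{supp}\,\chi$. If $\Omega$ is thin, it is negative on $H\cap\partial\{\chi>0\}$. It is nonpositive on $f(D)$. The local maximum principle in each fiber gives $H\cap\{\chi=1\}\subset f(D)$. Thus $H\subset f(A_2\cup D)$, and $f$ is admissible on $A\cup D$ by Lemma \ref{Lhull}.

Being $C^1$-close to $F$ along $A\cup D$, the map $f$ extends to a partial solution on this set. By \cite[Section 3.11]{Fbook}, some strictly plurisubharmonic function has a sublevel set in any given neighborhood of $A\cup D$, and a later one containing a sublevel set beyond the critical value, with no critical value in between. The first contains a fixed sublevel set slightly below $A$. The regular step applies to this function.

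We obtain injective holomorphic maps $f_j$ near sublevel sets exhausting $X$, each as close as we wish to the previous one on the previous set. They converge to a nondegenerate holomorphic map $X\to Y$, which is injective by Hurwitz's theorem.
\end{proof}

Theorem \ref{T1} follows from Theorem \ref{T2} and Proposition \ref{Pformal}.

\end{document}
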